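\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{\bf Exponentially many solutions of the Br\'ezis-Nirenberg problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every dimension $N\ge6$, on every smooth bounded domain and for every $\lambda>0$, the Br\'ezis-Nirenberg problem has at least $\exp(c\Lambda)$ sign-changing solutions with energy at most $\Lambda$. The proof maximizes a reduced energy over nested systems of a very large number of bubbles. It needs no symmetry or genericity assumption.
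\end{abstract}

\section{Introduction and statement of results}

We are concerned with the problem
\begin{equation}\label{BN}
-\Delta u=\lambda u+|u|^{2^*-2}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
where $\Omega\subset\R^N$ is a bounded domain of class $C^2$, $2^*=2N/(N-2)$, and $\lambda>0$. Its solutions are the critical points of
\[
E_\lambda(u)=\int\Big(\frac12|\nabla u|^2-\frac\lambda2u^2-\frac1{2^*}|u|^{2^*}\Big)dx,\qquad u\in H^1_0(\Omega).
\]
The question of how many solutions there are has been studied since the work of Br\'ezis and Nirenberg \cite{BN}. The main results are the following.
\begin{enumerate}
\item[(i)] For $N\ge7$ there are infinitely many solutions (Devillanova and Solimini \cite{DS}), and infinitely many change sign (Schechter and Zou \cite{SZ}). Cao et al.\ \cite{CPY} obtained infinitely many solutions for the $p$-Laplacian when $N>p^2+p$.
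\item[(ii)] For $4\le N\le6$, the results that hold for general $\lambda$ give a number of solutions comparable to $N$ (Clapp and Weth \cite{CW}, Chen et al.\ \cite{CSZ}). Mercuri and Perera \cite{MP} proved such bounds for the $p$-Laplacian with $N\ge p^2$. They also record a result of He et al.\ giving infinitely many solutions when $\lambda$ lies below the first eigenvalue.
\item[(iii)] Symmetric domains carry infinitely many solutions (Fortunato and Jannelli \cite{FJ} for $N\ge4$, Sun et al.\ \cite{SWY} for the ball in $\R^3$).
\item[(iv)] Bubble towers \cite{Pr} and solutions with a sign-changing profile \cite{NPW} exist as $\lambda\to0$. For $N=6$ there are also bubbling solutions near special values of $\lambda$ \cite{PV,LVWW}.
\end{enumerate}
For $N\le6$, Li et al.\ \cite[Open questions 2 and 4]{LVWW} ask whether a general domain carries infinitely many solutions. For $N\ge7$ we know of no better than linear lower bound, on a general domain, for the number of solutions below a given energy. Our result is as follows.

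\begin{theorem}\label{main}
Let $N\ge6$ and $\lambda>0$. There is $c>0$ such that, for all large $\Lambda$, problem \eqref{BN} has at least $\exp(c\Lambda)$ sign-changing solutions with $c\Lambda\le E_\lambda(u)\le\Lambda$.
\end{theorem}

The case $N=6$ is the endpoint $N=p^2+p$, $p=2$, of the range that motivated \cite{MP}. There the theorem answers the questions just quoted.

\begin{corollary}
If $N=6$, then \eqref{BN} has sign-changing solutions of arbitrarily large energy for every $\lambda>0$.
\end{corollary}

Our method does not cover $N\le5$ or $p\ne2$.

After a large dilation of $\Omega$, our solutions are close to $1$ on most of the domain. They are held at this height by many small negative \emph{cells}. The simplest cell is a standard bubble together with a sign-changing entire solution, which acts as a dipole. Cells can be placed in the core of the bubble of a larger cell. A few generations of this produce a cell that reacts so strongly to the surrounding function that the energy becomes convex in that function. We then maximize over the remaining parameters, and show that the maximum is interior by moving one cell at a time. Each innermost cell carries a tower with two choices at each floor, which gives the exponential count.

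The sign-changing profiles are those of del Pino et al.\ \cite{DMPP}, and we use their nondegeneracy, due to Musso and Wei \cite{MW}. The idea of inverting them about a point of the nodal set is from \cite{SWY}, and redundant conformal parameters are also used in \cite{NPW}. Maximizing over the positions of many peaks goes back at least to Cerami et al.\ \cite{CPS}; see \cite{WZ} for a recent minimax scheme with many bubbles. Our separation argument adapts one for Coulomb gases, attributed to Lieb in \cite{RS}.

Section \ref{S2} contains the abstract results on cells, Section \ref{S3} constructs the cells, and Section \ref{S4} proves Theorem \ref{main}.

\section{Abstract results on systems of cells}\label{S2}

Set
\[
k=\frac{N-2}2,\qquad \vartheta=\frac{N^2-6N+4}N>0,\qquad f_\tau(u)=|u|^{2^*-2}u+\tau u,
\]
and let $\Gamma(x)=c_N|x|^{2-N}$ be the fundamental solution of $-\Delta$. A cell has a small tolerance $\delta$, a large size $K$, and a small length $\ell$, chosen in this order. We write
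\[
\eta=\ell^k,\qquad e=\eta^2,\qquad \rho=K\ell,\qquad s=K^{-N},
\]
so that $e\,\Gamma(\rho)=\Gamma(K)$. The symbol $o(1)$ refers to $\ell\to0$ and is uniform in all parameters.

We often use the following form of the implicit function theorem. Let $\A(\pi,w)$ be $C^2$, with $w$ in a ball of a Hilbert space. Suppose that $\partial_w^2\A$ stays close to a fixed invertible operator and that $\partial_w\A$ is small at the center. Then there is a unique critical point $w(\pi)$, and \emph{eliminating} $w$ means passing to $\A(\pi,w(\pi))$. The gradient of this function is $\partial_\pi\A$ and its Hessian is the Schur complement. So elimination preserves $C^{2,\alpha}$ bounds, and it is continuous in $C^2$ at functions with uniformly continuous Hessian. It also preserves a strict inequality $\A_0<\A_1$, as one sees by differentiating along the segment from $\A_0$ to $\A_1$.

For $h\in H^{1/2}(\partial B_\rho)$ let $H$ be its harmonic extension and $\bar h$ its mean, and put $\|h\|^2=\bar h^2+\rho^{2-N}\int|\nabla H|^2$. The \emph{force} on $u\in H^1(B_\rho)$ is the gradient at $\xi=0$ of $E_\tau(u\circ\Psi_\xi^{-1})$, where $\Psi_\xi$ is the translation by $\xi$ on $B_{\rho/2}$ and the identity near $\partial B_\rho$.

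\begin{definition}
Fix $b_0,a_0>0$, a compact interval $T$, and a smooth function $\gamma(t,b)$ with $\gamma_b>0$. A \emph{cell with law $\gamma$} has a compact parameter space $\Theta$. To each $\theta\in\Theta$, $t\in T$ and $h$ with $\|h-b_0\|\le2a_0$ it assigns continuously a function $u\in H^1(B_\rho)$ with trace $h$ and a number $I(\theta,t,h)$. With $\tau=t\ell^\vartheta$, we require:
\begin{enumerate}
\item[$(C_1)$] For some constant $I_\infty$, the function $e^{-1}\big(I-I_\infty-\frac12\int|\nabla H|^2\big)$ is within $\delta$ of $\gamma(t,\bar h)$ in the $C^2$ norm with respect to $(t,h)$.
\item[$(C_2)$] In the shell $\rho/2<|x|<\rho$ we have $-\Delta u=f_\tau(u)$ and $\rho^{2-N}\int|\nabla(u-H)|^2\le\delta^2$. The normal derivative of $u$ is $\partial_hI$.
\item[$(C_3)$] Call $\theta$ \emph{dominated} if $I(\theta',\cdot,\cdot)>I(\theta,\cdot,\cdot)$ for some $\theta'$. Near a parameter $\theta$ that is not dominated, $\Theta$ is a manifold, $I$ is $C^2$, and $I=E_\tau(u)$. If moreover $\partial_\theta I=0$ and the force on $u$ vanishes, then $-\Delta u=f_\tau(u)$ in $B_\rho$.
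\end{enumerate}
\end{definition}

We place cells at points $x_i$ in an ambient functional $\int\big(\frac12|\nabla v|^2-\tilde F(x,v)\big)$. Here $\tilde f=\partial_v\tilde F$ is $f_\tau$ or a modification of it with bounded derivative. Let $I_0(h)$ be the critical value near $H$ of the ambient functional in the ball $B_\rho(x_i)$. It equals $\frac12\int|\nabla H|^2+o(e)$ in $C^2$.

Put $r=e^{-1}(I-I_\infty-I_0)-\gamma$. Extend $\gamma$ to all $b\in\R$ so that $\gamma_b$ lies between positive constants and has bounded derivatives. Let $\chi(h)$ be a smooth cutoff, equal to $1$ for $\|h-b_0\|\le a_0$ and supported in $\|h-b_0\|<2a_0$, and set
\begin{equation}\label{ext}
J(\theta,t,h)=\gamma(t,\bar h)+\chi(h)\,r(\theta,t,h)+(1-\chi(h))\,r(\theta,t,b_0).
\end{equation}
Then $\|J-\gamma\|_{C^2}\le C\delta$ for all $h$, and domination of $\theta$ passes from $I$ to $J$. The energy of the system is
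\[
\A(v)=\int\Big(\frac12|\nabla v|^2-\tilde F(x,v)\Big)+\sum_i e\,J\big(\theta_i,t,v|_{\partial B_\rho(x_i)}\big).
\]

Let $\sigma_x$ be the uniform probability measure on $\partial B_\rho(x)$, and write
\[
\bar v(x)=\int v\,d\sigma_x,\qquad [v]_x^2=\rho^{2-N}\int_{B_{4\rho}(x)}|\nabla v|^2 .
\]
The derivative $s_i$ of the $i$th cell term is supported on $\partial B_\rho(x_i)$ and satisfies
\begin{equation}\label{src}
s_i[\varphi]=e\gamma_b\,\bar\varphi(x_i)+O(\delta e)\big(|\bar\varphi(x_i)|+[\varphi]_{x_i}\big).
\end{equation}

We call the points \emph{$(S,\kappa)$-admissible} if $|x_i-x_j|\ge9\rho$ for $i\ne j$ and
\begin{equation}\label{adm}
\sum_{i\ne j\in\mathcal S}e\,\big(\Gamma(x_i-x_j)-\Gamma(S)\big)_+\le\kappa\,\#\mathcal S\qquad\text{for every set of indices }\mathcal S.
\end{equation}
The local potential of the points is
\[
P_S(x)=\sum_i e\,\big(\Gamma(\max\{\rho,|x-x_i|\})-\Gamma(S)\big)_+ .
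\]
Deleting a point preserves admissibility. So does adding a point $x$, at distance at least $9\rho$ from the others, with $P_S(x)\le\kappa/2$. If $P_S(x_i)<\kappa$ for all $i$, where the $i$th term may be omitted, then \eqref{adm} is strict.

\begin{lemma}\label{trace}
Let $\kappa\ge\Gamma(K)$, and let admissible points lie in a set of diameter at most $S/2$. Then $\sum_ie\le C\kappa S^{N-2}$, and
\[
\sum_ie\big(\bar\psi(x_i)^2+[\psi]_{x_i}^2\big)\le C\kappa\int|\nabla\psi|^2\qquad\text{for }\psi\in D^{1,2}(\R^N).
\]
\end{lemma}

\begin{proof}
The first bound is \eqref{adm} for the full set of indices. The bound on $[\psi]$ holds because the balls $B_{4\rho}(x_i)$ are disjoint.

Let $\mu=\sum e\sigma_{x_i}$ and let $F$ be compact. Average \eqref{adm} over the random set that contains each $i$ independently with probability $\sigma_{x_i}(F)$. Together with $e\,\Gamma*\sigma_{x_i}\le\Gamma(K)$, this gives $\iint_{F\times F}\Gamma\,d\mu\,d\mu\le C\kappa\mu(F)$. Hence $\mu(F)\le C\kappa\operatorname{cap}F$. We conclude by Maz'ya's inequality \cite{Ma},
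\[
\int\psi^2d\mu\le4\sup_F\frac{\mu(F)}{\operatorname{cap}F}\int|\nabla\psi|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{field}
Fix $M_1\ge0$ and a small $S>0$. Suppose that $-\Delta v+M_1v=F-\sum s_i$ in $B_{2S}(x)$ with $|F|\le C_0$, and that $\sum e$ and $\|v\|_{L^2}$ stay bounded in this ball. Let $\mathfrak m$ be the mean of $\bar v$ over $\partial B_S(x)$. Then
\begin{equation}\label{mv}
\bar v(x)=\lambda_S\,\mathfrak m-P+O(S^2)+o(1),\qquad cP_S(x)\le P\le CP_S(x),
\end{equation}
where $1-CS^2\le\lambda_S\le1$. If $x$ is one of the points, or is at distance at least $9\rho$ from all of them, then $[v]_x\le CP_S(x)+o(1)$. The constants depend only on $N$, $M_1$, $C_0$ and the bounds for $\gamma_b$.
\end{lemma}

\begin{proof}
Let $\varphi_0$ be the Green function of $-\Delta+M_1$ in $B_S(x)$ with pole $x$, extended by zero. It is comparable to $(\Gamma(\cdot-x)-\Gamma(S))_+$, and we let $\lambda_S$ be its flux. Test the equation with $\varphi=\varphi_0*\sigma_0$. We have $\int\varphi\le CS^2$ and $[\varphi]_{x_i}\le C\bar\varphi(x_i)+O(\rho S^{1-N})$, so \eqref{src} gives \eqref{mv}.

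Next, subtract from $v$ the potentials of the sources with $|x_i-x|\le S/2$. The remainder has bounded gradient near $x$. By \eqref{src}, the $i$th potential contributes at most $Ce\,\Gamma(\max\{\rho,|x-x_i|\})$ to $[v]_x$.
\end{proof}

\begin{lemma}\label{marg}
Let $\B$ be obtained from $\A$ by adding a cell at $x$, and let $v$ and $v'$ be critical points of $\A$ and $\B$. Suppose that $\B''$ is bounded on the segment $[v,v']$ and that its average there has bounded inverse. Suppose also that $\|(\B''+\Delta)\varphi\|\le\delta_1\|\nabla\varphi\|_2$ on the segment, for $\varphi$ supported in $B_{\sqrt\ell}(x)$. Then $\|v'-v\|^2\le Ce\,\Gamma(K)$ and
\begin{equation}\label{mg}
\B(v')-\A(v)=e\Big(J(\theta,t,v)-\tfrac12\Gamma(K)\gamma_b(t,\bar v(x))^2+O\big((\delta+\delta_1)\Gamma(K)\big)+o(1)\Big).
\end{equation}
\end{lemma}

\begin{proof}
The source of the new cell is $\B'(v)$. Let $\varphi$ be its Newtonian potential, cut off at radius $\sqrt\ell$. By \eqref{src},
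\[
\|\nabla\varphi\|_2^2=e\,\Gamma(K)\big(\gamma_b^2+O(\delta)+o(1)\big).
\]
The averaged Hessian maps $v'-v$ to $-\B'(v)$, and it maps $\varphi$ to $\B'(v)+O(\delta_1+o(1))\|\nabla\varphi\|_2$. So $v'-v=-\varphi+O(\delta_1+o(1))\|\nabla\varphi\|_2$, and Taylor's formula gives \eqref{mg}.
\end{proof}

For constant traces $b$, the first two terms in \eqref{mg} form a function of $b$ with derivative at least $c>0$. Suppose that $\bar v(x)\le\bar v(x^*)+Cs^2-D$ with $D\ge0$. Then putting a given cell at $x^*$ instead of $x$ raises the critical value by at least
\begin{equation}\label{exch}
e\Big(cD-C\delta\big([v]_x+[v]_{x^*}\big)-C(\delta+\delta_1)\Gamma(K)-o(1)\Big).
\end{equation}

\begin{lemma}\label{glue}
Let $v$ be a critical point of $\A$ with $|\bar v(x_i)-b_0|+[v]_{x_i}<a_0$. Replace $v$ in $B_\rho(x_i)$ by the function $u$ of the cell. The result has no jump in its normal derivative on the sphere. For $\rho\le|x-x_i|\le3\rho$ it differs from $\bar v(x_i)$ by at most $C([v]_{x_i}+\delta)+o(1)$.
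\end{lemma}

\begin{proof}
Here $\chi=1$, and $I_0$ cancels the ambient energy in the ball. So the first claim follows from $(C_2)$. After scaling $\rho$ to $1$, the glued function satisfies $|\Delta u|\le C\rho^2(1+|u|^{2^*-1})$ for $1/2<|x|<4$. There it is within $C([v]_{x_i}+\delta)$ of $\bar v(x_i)$ in $H^1$. The Br\'ezis-Kato argument and interior estimates finish the proof.
\end{proof}

\section{Construction of cells}\label{S3}

The M\"obius group $G$ acts on $D^{1,2}(\R^N)$ and preserves $E_0$. A critical point of $E_0$ is \emph{nondegenerate} if the kernel of its Hessian is the tangent space of its orbit. The standard positive bubble $U$, centered at $0$, is nondegenerate, and translations and dilations generate its kernel. By \cite{MW}, in each dimension there are nondegenerate sign-changing critical points of arbitrarily large energy. We fix two, $Q^1$ and $Q^2$, with different energies.

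For each profile $Z\in\{U,Q^1,Q^2\}$, choose a finite-dimensional space of test functions in $C_c^\infty(\R^N)$ that is in $L^2$-duality with the kernel. By unique continuation, we may take the supports in $\{1<|x|<2\}$ for $U$, and in $\{Q^j\ne0\}$ for $Q^j$. A \emph{bubble} $V=\pm g\cdot Z$ imposes the \emph{constraints} that $g^{-1}\cdot(u-V)$ be orthogonal to these test functions.

To differentiate with respect to $g$, we \emph{transport} $u$ by a map $u\mapsto\phi\,u\circ\Psi^{-1}$. This map is chosen to be the action of $g'g^{-1}$ near the bubble and the identity away from it. It carries the constraints for $g$ to those for $g'$, and the transported energy is smooth in $g'$. The balls of cells are moved in the same way.

It follows that the derivative of a constrained critical value along a generator $X$ of $G$ is the Lagrange multiplier paired with $Xu$. Suppose $u$ is close to $V$ on the supports of the test functions. By duality, the multiplier then vanishes as soon as these derivatives vanish for generators that span the kernel.

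Let $Q$ be $Q^1$ or $Q^2$. For $g\in SO(N+1)\subset G$ write $Q_g=g\cdot Q$, which is of class $C^3$. The set
\[
\Theta_0=\{g:Q_g(0)=0,\ \nabla Q_g(0)\ne0\}
\]
is a hypersurface in $SO(N+1)$. It is nonempty by Hopf's lemma. On $\Theta_0$ put
\[
\omega=\frac{\nabla Q_g(0)}{|\nabla Q_g(0)|},\qquad
\beta(g)=\Big(\frac{(N-2)c_N}{|\nabla Q_g(0)|}\Big)^{4/N}\int\frac{Q_g^2}{|x|^4}\,dx .
\]
The sublevel sets of $\beta$ are compact, so $\beta$ has a minimum $\beta_0>0$. We let $g$ range over $\{\beta\le\beta_0+\delta_2\}$, with $\delta_2$ small compared with the desired tolerance and fixed before $K$.

We rescale the ball of a cell to $B_K$. The boundary datum becomes $\eta h$ and the linear coefficient becomes $t\ell^{\vartheta+2}$. The \emph{main bubble} is
\[
V_1=-\eps^{-k}U(x/\eps),\qquad \alpha\eps^k=\eta q,\qquad \alpha=\int U^{2^*-1}.
\]
The \emph{dipole} is the M\"obius image of $Q$ given by
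\[
V_2(y+x)=\frac{\sigma^k}{|x|^{N-2}}\,Q_g\Big(\sigma\Big(\frac x{|x|^2}+\frac{z\,\omega}{(N-2)p}\Big)\Big),\qquad
\sigma^{k+1}|\nabla Q_g(0)|=(N-2)c_N\eta p.
\]
The variables $q,p>0$, $z\in\R$ and $y\ne0$ range over compact sets that do not depend on $K$.

For small $\ell$, the map from $(y,p,z,g)$ to $G$ is a submersion. Indeed, at $z=0$ the variables $(y,\sigma,g)$ are Iwasawa coordinates. They parametrize the hypersurface of elements whose inverted profile vanishes at the origin, and $z$ moves transversally to it. The same holds when $\sigma z$ is small.

In the \emph{core coordinates} $v(x)=-\eps^ku(\eps x)$, the main bubble is $U$ and the linear coefficient is
\begin{equation}\label{core}
\tau'=t\,(q/\alpha)^{2/k}\,\ell^{\vartheta+4}.
\end{equation}
We allow the nonlinearity to be truncated for $|x|<1$ in these coordinates, so that it is bounded there and unchanged for $|v|\le2U(0)$.

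\begin{lemma}\label{base}
Let $\pi=(q,t,h,y,p,z)$. For small $\ell$, the energy has a unique critical point near $V_1+V_2$ with trace $\eta h$ under the constraints of $V_1$ and $V_2$. The inverse of its Hessian is bounded independently of $K$. Let $I$ be its energy. As $\ell\to0$ and then $K\to\infty$, the function $\eta^{-2}(I-E_0(U)-E_0(Q))-\frac12\int|\nabla H|^2$ converges in $C^2$ with respect to $\pi$ to
\begin{equation}\label{model}
qb-z\big(b-q\Gamma(y)\big)+pq\,\omega\cdot\nabla\Gamma(y)-\frac{t\beta}2\,p^{4/N},\qquad b=\bar h.
\end{equation}
If $V_2$ is omitted, the same holds with limit $qb$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto $H_0^1(B_K)$, and put $W=\Pi V_1+\Pi V_2+\eta H$.

\emph{Invertibility.} Suppose that $\|\nabla\psi\|_2=1$, that $\psi$ satisfies the linearized constraints, and that the constrained Hessian at $W$ applied to $\psi$ tends to zero. Rescale at either bubble. A weak limit of $\psi$ solves the linearized equation up to a multiplier, and testing with the kernel shows that the multiplier is zero. The constraints then force the limit to vanish. Hence $\int|W|^{2^*-2}\psi^2\to0$ and $\|\nabla\psi\|_2\to0$, a contradiction.

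\emph{Expansion.} Define the distributions
\[
\mathfrak s_1[\varphi]=-q\varphi(0),\qquad \mathfrak s_2[\varphi]=z\varphi(y)+p\,\omega\cdot\nabla\varphi(y),\qquad \mathfrak s=\mathfrak s_1+\mathfrak s_2.
\]
By the formulas for $V_j$, we have $V_j/\eta\to\Gamma*\mathfrak s_j$ in $C^1$ away from the centers, and $\int_{B_K}|V_j|=O(\eta)$. Let $\varphi$ be bounded in $C^1$ with $\Delta\varphi=o(1)$. Green's identity on a fixed ball about the $j$th center gives $\eta^{-1}\int f_0(V_j)\varphi=\mathfrak s_j[\varphi]+o(1)$, the integral being over that ball. By the choice of $\vartheta$,
\[
t\ell^{\vartheta+2}\int V_2^2=\eta^2\big(t\beta p^{4/N}+o(1)\big),\qquad \ell^{\vartheta+2}\int V_1^2=o(\eta^2).
\]

Near the $j$th center we have $W-V_j=O(\eta)$. Also $|V_j|^{2^*-2}\to0$ in $L^r$ for every $r<N/2$. So the derivative of the energy at $W$ is $o(\eta)$ in $H^{-1}$, and $W$ violates the constraints by $o(\eta)$. Thus the critical point exists, lies within $o(\eta)$ of $W$, and has the energy of $W$ up to $o(\eta^2)$.

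Expanding the nonlinearity to first order about each $V_j$, we find that the function in the statement equals
\[
-\mathfrak s[H]-\mathfrak s_2[\Gamma*\mathfrak s_1]+\frac12(\mathfrak s\otimes\mathfrak s)[\mathcal H_K]-\frac{t\beta}2p^{4/N}+o(1).
\]
Here $\mathcal H_K$ is the regular part of the Green function of $B_K$. On bounded sets, $\mathcal H_K$ and $H-\bar h$ are $O(1/K)$ together with their derivatives. So the explicit terms converge to \eqref{model} in $C^2$.

\emph{Derivatives.} Fix $K$ and a base point $\pi_0$, with critical point $u_0$. Nearby values of $(q,y,p,z)$ are reached by M\"obius maps that are independent of $\ell$, and are close to the identity on fixed balls about the centers. We transport by these maps.

By conformal invariance, the transported energy depends on these variables only through the linear term and through integrals over two fixed annuli. On the annuli $u_0=O(\eta)$ in $H^1$. Moreover $\ell^{\vartheta+2}\int u_0^2=O(\eta^2)$.

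Write $u=u_0+\eta(w+\tilde h)$, where $\tilde h$ is a linear extension of $h-h_0$ supported near $\partial B_K$. Subtract the energy of $u_0$ and divide by $\eta^2$. The resulting \emph{normalized functional} of $(\pi,w)$ is bounded in $C^{2,4/(N-2)}$ on bounded sets, uniformly in $\ell$. Eliminating $w$ preserves this bound. By interpolation, the $o(1)$ above is therefore $o(1)$ in $C^2$.
\end{proof}

The function \eqref{model} has a critical point in $(y,p,z)$, at which $y=-d\omega$, $q\Gamma(d)=b$, and $p$ minimizes $(N-2)bp/d-\frac12t\beta p^{4/N}$. It is nondegenerate. The direction of $y$ is a nondegenerate maximum, and the Hessian in $(z,d,p)$ has determinant $-(q\Gamma'(d))^2$ times the second derivative in $p$. Eliminating these variables leaves
\begin{equation}\label{crown}
qb-c\,(t\beta)^{N/(N-4)}q^{\xi}\,b^{-(N-1)\xi},\qquad \xi=\frac4{(N-2)(N-4)}<1.
\end{equation}
This has a nondegenerate minimum in $q$. Eliminating $q$ and setting $\beta=\beta_0$ gives a law
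\[
\gamma_0(t,b)=-c\,t^{\nu_0}b^{-\mu_0},\qquad \nu_0=(N-2)/\vartheta,\quad\mu_0>0.
\]

In this way we obtain a cell with law $\gamma_0$ and parameter $\theta=g$. Properties $(C_1)$ and $(C_2)$ follow from Lemma \ref{base}. Since \eqref{crown} decreases with $\beta$, the parameters with $\beta=\beta_0+\delta_2$ are dominated when $K$ is large. At the other parameters, stationarity in $(y,p,z,g)$ makes the multiplier of $V_2$ vanish. Stationarity in $q$ and vanishing of the force then do the same for $V_1$. This proves $(C_3)$.

Next we put cells, called \emph{children}, into the core of $V_1$. Their data carry primes, and they work at the height $b_0'=U(0)$, with a fixed small $a_0'$.

\begin{proposition}\label{tower}
Let $b_0=U(0)$. For any $T$ and $\delta$, all large $K$, and all small $\ell$, the following holds for every word $(Q_1,\dots,Q_l)$ in the letters $Q^1,Q^2$. There is a cell with the law $\gamma_0$ of the profile $Q_1$ whose dipole has profile $Q_1$ and which, if $l>1$, carries one child of the same kind for the word $(Q_2,\dots,Q_l)$. The bounds on $K$ and $\ell$ do not depend on the word.
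\end{proposition}

\begin{proof}
We use induction on $l$, with the same $K$ at all floors and with no truncation. We may assume $T\supset[1/2,2]$. The child has a position $x'\in\bar B_{r_1}$ in core coordinates, where $r_1$ is small and fixed. Its position and its parameter are added to $\theta$.

Near a base point $\pi_0$, choose $\ell'$ by $\ell'^{\,\vartheta}=\tau'(\pi_0)$. Then $\ell'=o(\ell)$, and $t'=\tau'/\ell'^{\,\vartheta}\in[1/2,2]$ near $\pi_0$. Add the term $e'J'$ to the functional of Lemma \ref{base}. Its second derivative in $u$ is $O(\Gamma(K))$, so the Hessian remains invertible. Its first derivative in $u$ is $O(\eta')$, so the critical point moves by $O(\eta'\Gamma(K)^{1/2})=o(\eta)$. The old critical point is $U+o(1)$ in $C^1(B_1)$. Hence the cutoff in \eqref{ext} equals $1$ near the new trace.

The derivative $\dot u$ of the old critical point with respect to $\pi$ has norm $O(\eta)$ and solves a linear equation in the core. So it is $O(\eta)$ in $C^1(B_{1/2})$, and $(e'J')''\dot u=O(\eta\eta')$. The Schur complement formula now shows that the child changes $\eta^{-2}I$ by $o(1)$ in $C^2$.

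The resulting function $u$ is critical under the constraints of all bubbles of the tower, and is stationary in the variables $(q,y,p,z)$ of all higher floors. These conditions do not involve $\ell'$. For any choice of $\ell'$ with $t'\in[1/2,2]$, this solution lies well inside the neighborhoods where the eliminations are unique. So it does not depend on $\ell'$, and the local definitions agree. Eliminating $(y,p,z,q)$ gives $(C_1)$ and $(C_2)$.

By \eqref{mg}, a child with $|x'|=r_1$ is dominated by the same child at $x'=0$, provided $\Gamma(K)\ll r_1^2$. Domination of the parameter of the child passes to the parent, since elimination is monotone. At the remaining parameters, stationarity in $x'$ says that the force on the child vanishes. So the child solves the equation by induction, and $(C_3)$ follows as before.
\end{proof}

\begin{proposition}\label{gas}
Suppose that cells with a law $\gamma'=-c\,t^{\nu}b^{-\mu}$, where $c,\nu,\mu>0$, exist for every compact $T'\subset(0,\infty)$, every tolerance, and all large $K'$. Let $c_2>0$. Then, with or without the dipole, one can put children into the core of $V_1$ so that the term
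\[
-c_2\,t^\nu q^{\zeta},\qquad \zeta=2\nu/k,
\]
is added to the limit in Lemma \ref{base}, up to an arbitrarily small error in $C^2$. Whenever the parameters of the children are not dominated, and the critical value is stationary in them, all children solve the equation and the truncation is inactive.
\end{proposition}

\begin{proof}
We truncate the nonlinearity in the core and take $\ell'=\ell^{1+4/\vartheta}$. By \eqref{core}, $t'=t(q/\alpha)^{2/k}$ lies in a compact interval. Choose the number $n$ of children so that
\[
ne'\gamma'(t',U(0))=-e\,\big(c_2t^\nu q^\zeta+o(1)\big).
\]
Then $ne'\le Ce\to0$. The positions range over the $(1,\Gamma(K'))$-admissible configurations in $\bar B_{r_1}$. A regular grid shows that such configurations exist. We choose $r_1$, then $\delta'$, then $K'$, all after $K$.

The transport in Lemma \ref{base} preserves core coordinates. So the children add to the normalized functional a term
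\[
\eta^{-2}\sum_i e'J'(\theta_i,t',v_0+\eta w),
\]
where $v_0=U+o(1)$ in $C^1(B_{1/2})$. By Lemma \ref{trace} and the Cauchy-Schwarz inequality, its derivatives involving $w$ are $O(\Gamma(K')^{1/2})$ on bounded sets. Its value and its derivatives in $t'$ are those of $-c_2t^\nu q^\zeta$, up to $O(r_1+\delta'+\Gamma(K')^{1/2})+o(1)$. Eliminating $w$ proves the first claim.

Now delete the $i$th child, and let $v$ and $P_S$ refer to the remaining system. Since $v\to U$ in $H^1(B_1)$, Lemma \ref{field} with $S=s'$ gives, for $|x|\le r_1$,
\begin{equation}\label{inner}
\bar v(x)=U(x)-P+O(s'^2)+o(1),\qquad cP_{s'}(x)\le P\le CP_{s'}(x).
\end{equation}
Also $P_1=P_{s'}+o(1)$. The mean of $P_1$ over $B_{s'}$ tends to zero, so some $x^*\in B_{s'}$ has $P_1(x^*)=o(1)$. This site is admissible and does not depend on $\pi$.

Lemma \ref{marg} applies with $\delta_1=O(\Gamma(K'))$. By \eqref{exch} and \eqref{inner}, moving the child to $x^*$ increases the critical value for every $\pi$ if $|x_i|=r_1$ or $P_1(x_i)\ge\Gamma(10K')$. By monotonicity, improving a dominated $\theta_i$ increases it as well.

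So a configuration that is not dominated is an interior point of the admissible set, and no $\theta_i$ is dominated. By \eqref{inner} and Lemma \ref{field}, all traces are then close to $U(0)$, and Lemma \ref{glue} applies.

Outside the balls of the children, the function $(|v|-\frac32U(0))_+$ on $B_1$ vanishes near all boundaries. Its Laplacian is bounded below and its $L^2$ norm is $o(1)$. Hence it is $o(1)$ uniformly, and the truncation is inactive. This persists for nearby parameters. Stationarity in $x_i$ therefore says that the force on the $i$th child vanishes, and $(C_3)$ for the child concludes the proof.
\end{proof}

If $\zeta<1$, we omit the dipole and eliminate $q$ from $qb-t^\nu q^\zeta$. This gives a cell with a law of the same form and with a new exponent $\tilde\zeta$, where $1/\tilde\zeta=1/\zeta-1$. Property $(C_3)$ holds by Proposition \ref{gas} and the argument used for $V_1$ above.

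We start from the cells of Proposition \ref{tower}, with $Q_1=Q^1$. For these, $1/\zeta=\vartheta/4=(N-6+4/N)/4$, which is not an integer. So after $\lfloor\vartheta/4\rfloor$ steps we reach cells with $\zeta>1$.

We use these as children once more, now with a dipole of profile $Q^1$, with $t=1$ and $b_0=1$, and without eliminating $q$. By \eqref{crown} the model is
\[
\gamma(q,b)=qb-c_1q^\xi b^{-(N-1)\xi}-c_2q^\zeta .
\]
For $x\in(0,1)$, define $q_0$ and $c_2$ by $c_1\xi q_0^{\xi-1}=x$ and $c_2\zeta q_0^{\zeta-1}=1-x$. At $(q_0,1)$ we then have
\[
\gamma_q=0,\qquad c_*:=\gamma_b>0,\qquad \gamma_{qb}>1,\qquad q_0\gamma_{qq}=x(1-\xi)-(1-x)(\zeta-1).
\]
So we can let $\gamma_{qq}\uparrow0$ while $q_0$, $c_*$, $\gamma_{qb}$ and $\gamma_{bb}$ converge. Substitute
\[
q=\tilde q+\frac{\gamma_{qb}}{|\gamma_{qq}|}\,(\bar h-1).
\]
The resulting function $\tilde\gamma(\tilde q,b)$ has $\tilde\gamma_{bb}=\gamma_{bb}+\gamma_{qb}^2/|\gamma_{qq}|$ at $(q_0,1)$, and this is as large as we please. We have proved the following.

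\begin{proposition}\label{top}
For every large $M$ there are $a_0>0$ and cells, of any tolerance, with $b_0=1$, in which $\tilde q\in[q_0-a_0,q_0+a_0]$ takes the place of $t$ and $\tau=\ell^\vartheta$. Their law can be extended so that
\begin{gather*}
c_*/4\le\tilde\gamma_b\le4c_*,\qquad 0\le\tilde\gamma_{bb}\le2M,\qquad \tilde\gamma_{bb}\ge M\ \text{ for }|b-1|\le c_*/8M,\\
\tilde\gamma(\tilde q,1)\le\tilde\gamma(q_0,1)-c\,(\tilde q-q_0)^2.
\end{gather*}
The constant $c_*$ stays in a compact subset of $(0,\infty)$ as $M\to\infty$. In $(C_2)$, $\partial_hI$ has an extra term, a constant multiple of $(\partial_{\tilde q}I)\sigma_0$. In $(C_3)$ we also assume $\partial_{\tilde q}I=0$.
\end{proposition}

The extra term only adds $C\,\Gamma(K)$ to the bound in Lemma \ref{glue}. All innermost cells carry the same word, and all constants are independent of it.

\section{Proof of the main theorem}\label{S4}

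We dilate $\Omega$ to $\Omega_R=R\Omega$. The equation becomes $-\Delta u=f(u)$ with $f=f_\tau$ and $\tau=\lambda R^{-2}$, and the energy is unchanged. Define $\ell$ by $\ell^\vartheta=\tau$, so that $\ell\to0$ as $R\to\infty$. Let $F$ be the primitive of $f$, and let $d(x)$ be the distance to $\partial\Omega_R$.

For small $\eps_0>0$ let $w_0$ be the increasing solution of
\[
-w_0''=w_0^{2^*-1}-\eps_0,\qquad w_0(0)=0,\quad w_0(L)=1,\quad w_0'(L)=0,
\]
extended by $1$ beyond $L$. As $\eps_0\to0$,
\[
L\to\sqrt{2^*/2}\int_0^1(1-w^{2^*})^{-1/2}dw\le\frac\pi2\sqrt{2^*/2}.
\]
Since $2^*\le3$, we can fix $\eps_0$ so that $(2^*-1)L^2<\pi^2$. Choose $L_1>L$ and $\mu_1>2^*-1$ with $\mu_1L_1^2<\pi^2$. Integration along normals then shows that, for a large fixed $M_1$ and all large $R$,
\begin{equation}\label{layer}
\int|\nabla\psi|^2-\mu_1\int_{d<L_1}\psi^2+M_1\int_{d\ge L_1}\psi^2\ge c_0\|\psi\|_{H^1}^2,\qquad\psi\in H_0^1(\Omega_R).
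\end{equation}

The remaining constants are chosen in the order
\[
A,\ d_0;\qquad M,\ a_0;\qquad s_0;\qquad a;\qquad \delta;\qquad K;\qquad R,
\]
where $d_0$, $a_0$, $s_0$, $a$ and $\delta$ are small and the others are large.

Put $S=8\sqrt N s_0$. A \emph{configuration} consists of any number $m\ge0$ of cells from Proposition \ref{top}, with parameters $(\theta_i,\tilde q_i)$ and $(S,AS^2)$-admissible positions in $\{d\ge d_0\}$. The configurations form a compact set.

Divide $\R^N$ into cubes of side $s_0$, and call a cube \emph{deep} if it lies in $\{d>L\}$. For a deep cube $D$, let $\varphi_D$ be a standard bump function supported in $D$, and put
\[
\varrho_D=\frac{c_*\sum_ie\,\varphi_D(x_i)}{\int\varphi_D}.
\]
Let the weight $\chi_D\in[0,1]$ be a smooth function of $\varrho_D$, equal to $0$ for $\varrho_D\le1/16$ and to $1$ for $\varrho_D\ge1/8$. On $D$ we use the ambient potential $\tilde F=F_1+\chi_DF_2$, where
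\[
F_1(v)=F(1)+f(1)(v-1)-\tfrac{M_1}2(v-1)^2,\qquad F_2(v)=(F-F_1)(v)\,\phi\Big(\frac{v-1}a\Big).
\]
Here $\phi$ is a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Thus $|F_2^{(j)}|\le CM_1a^{2-j}$ for $j\le2$.

Outside the deep cubes we choose $\tilde f$, with bounded derivative in $v$, so that for a small fixed $\eps_1>0$:
\begin{itemize}
\item $\tilde f=f$ for $w_0(d)-\eps_1\le v\le1+\eps_1$;
\item $\tilde f\ge f(w_0(d))-\eps_0/2$ for $v\le w_0(d)$;
\item $\partial_v\tilde f\le\mu_1$, and $\tilde f+M_1v$ is bounded.
\end{itemize}
Then $|\tilde f+M_1v|\le C_0$ everywhere, with $C_0$ depending only on $N$ and $M_1$. Let $\A$ be the energy of the system on $H_0^1(\Omega_R)$.

\begin{lemma}\label{convex}
The functional $\A$ has a unique critical point $v$. It is a nondegenerate minimizer, and $\bar v\le C_1\min\{1,d\}$ with $C_1$ depending only on $N$ and $M_1$. Lemma \ref{marg} applies with $\delta_1\le Cs_0$. All this remains true if the weights come from a configuration that differs by one cell.
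\end{lemma}

\begin{proof}
A critical point satisfies $(-\Delta+M_1)v=(\tilde f+M_1v)-\sum s_i$. Test this with the Green potential $\varphi$ of $\sigma_x$ for $-\Delta+M_1$. Harnack's inequality and \eqref{src} give $s_i[\varphi]\ge0$,and the bound on $\bar v$ follows. We choose $d_0$ so that $3C_1d_0\le1/4$.

By Lemma \ref{trace} and Poincar\'e's inequality, every cube $D$ satisfies
\begin{equation}\label{loc}
\sum_{x_i\in D}e\le CAs_0^N,\qquad
\sum_{x_i\in D}e\big((\bar\psi(x_i)-\psi_D)^2+[\psi]_{x_i}^2\big)\le CAs_0^2\int_{2D}|\nabla\psi|^2,
\end{equation}
where $\psi_D$ is the mean of $\psi$ on $D$.

The gradient of the Green function is at most $C|x-y|^{1-N}\exp(-c|x-y|)$, uniformly in $R$. So the bounded term and the sources outside $4D$ produce a bounded gradient on $2D$. By \eqref{loc}, the sources in $4D$ produce Dirichlet energy $O(s_0^{N+2})$. Hence every critical point is locally bounded in $L^2$ and satisfies
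\begin{equation}\label{apriori}
\int_{2D}|\nabla v|^2\le Cs_0^N\qquad\text{for all cubes }D.
\end{equation}

We claim that $\A''\ge c_0/2$ at every $v$ satisfying \eqref{apriori}. By \eqref{loc}, the terms $J-\tilde\gamma$ contribute $O(\delta)\|\psi\|_{H^1}^2$. The terms $\tilde\gamma$ are convex. In view of \eqref{layer}, it is enough to absorb $\chi_D\int_DF_2''(v)\psi^2$ on the deep cubes with $\chi_D>0$. On such a cube $\sum_{x_i\in D}e\ge cs_0^N$. There are two cases.

Suppose first that $|v_D-1|\le c_*/16M$. By \eqref{loc}, \eqref{apriori} and Chebyshev's inequality, at least half of the cells in $D$ have $\tilde\gamma_{bb}\ge M$. They contribute at least
\[
cM\int_D\psi^2-CMAs_0^2\int_{2D}|\nabla\psi|^2,
\]
which suffices if $M$ is large compared with $M_1$.

Otherwise, by \eqref{apriori}, the set where $F_2''(v)\ne0$ occupies a fraction $O(s_0^2)$ of $D$. By the H\"older and Sobolev inequalities, the term to be absorbed is then at most a small multiple of $\|\psi\|_{H^1(D)}^2$. This proves the claim.

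The functional $\A$ is coercive, and it is the sum of a convex and a weakly continuous functional. So it has a minimizer. Condition \eqref{apriori} is convex, so the claim gives uniqueness. It also gives the invertibility needed in Lemma \ref{marg}. The bound on $\delta_1$ follows from Lemma \ref{trace} and \eqref{loc}.
\end{proof}

We now maximize the continuous function
\[
\Phi=\min\A-m\,e\,\tilde\gamma(q_0,1)
\]
over all configurations. Put $\delta_*=\delta+a^2+\Gamma(K)$. From here on, constants may depend on everything chosen before $a$, unless we say otherwise.

\begin{lemma}\label{max}
A maximizer is an interior point of the set of configurations with the same $m$, and $m\ge1$. No $\theta_i$ is dominated. For the maximizer and all nearby configurations, $\chi=1$ near every trace, and $\tilde f=f$ near the values of $v$ outside the balls.
\end{lemma}

\begin{proof}
Adding or deleting a cell changes at most one weight, by $O(e)$. This changes $\min\A$ by $O(ea^2)$. So by Lemma \ref{marg}, adding a cell at $x$ changes $\Phi$ by
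\begin{equation}\label{add}
e\big(\tilde\gamma(\tilde q,\bar v(x))-\tilde\gamma(q_0,1)+O(\delta_*)\big).
\end{equation}

\emph{Step 1: insertion.} Let $x^*$ maximize $\bar v$ over $\{d\ge d_0/2\}$, and suppose that $\bar v(x^*)\ge1/2$. Then $d(x^*)>3d_0$. By \eqref{mv} at the radii $s$ and $S$,
\[
P_s(x^*)\le Cs^2,\qquad P_S(x^*)\le C_2S^2,
\]
with $C_2$ depending only on $N$, $M_1$ and the range of $c_*$. We fix $A=4C_2$. Then $x^*$ is an admissible site. This argument applies to any configuration. At the maximizer, \eqref{add} with $\tilde q=q_0$ gives
\begin{equation}\label{up}
\bar v\le1+C\delta_*.
\end{equation}

\emph{Step 2: deletion.} Deleting the $i$th cell does not increase $\Phi$. It changes $\bar v(x_i)$ by $O(\Gamma(K))$. So \eqref{add} and \eqref{up} give
\[
|\bar v(x_i)-1|+(\tilde q_i-q_0)^2\le C\delta_*.
\]
Hence $\tilde q_i$ is interior and $d(x_i)>3d_0$. Lemma \ref{field} now gives $P_S(x_i)\le C_2S^2+C\delta_*<AS^2$ and $[v]_{x_i}\le C\delta_*$. In particular \eqref{adm} is strict and $\chi=1$ near every trace.

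\emph{Step 3: pointwise bounds.} By Lemma \ref{glue}, $|v-1|\le C\delta_*$ for $\rho\le|x-x_i|\le3\rho$. Farther from the cells, $v=\bar v+o(1)$ by the mean value inequality. Near $\partial\Omega_R$ we use the barrier from Lemma \ref{convex}. So $v\le1+C\delta_*$ outside the balls.

Outside the balls, $v-w_0(d)$ is superharmonic wherever it is negative. Indeed, there $\tilde f\ge1/2$ in the deep cubes and $\tilde f\ge f(w_0(d))-\eps_0/2$ elsewhere. On the other hand,
\[
-\Delta w_0(d)\le w_0(d)^{2^*-1}-\eps_0+O(1/R)\quad\text{for }d<L,
\]
and $\Delta w_0(d)=0$ for $d>L$. By the minimum principle, $v\ge w_0(d)-C\delta_*$ outside the balls.

In the deep cubes we thus have $|v-1|\le C\delta_*<a/2$, and this bound extends into the balls by the maximum principle. Testing the equation with $\varphi_D$ gives
\[
\sum_is_i[\varphi_D]\ge(1-Ca)\int\varphi_D.
\]
Since $\tilde\gamma_b\le4c_*$, it follows that $\varrho_D\ge1/5$. So $m\ge1$ and $\chi_D=1$, with room to spare, and $\tilde f=f$ near the values of $v$. The estimates of Steps 1 and 2 persist, with larger constants, for nearby configurations. Therefore so do those of Step 3.

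\emph{Step 4: separation.} Suppose that $|x_i-x_j|=9\rho$. Delete the $i$th cell, and let $v$ and $x^*$ be as in Step 1 for the remaining system. Then $P_s(x_i)\ge c\,\Gamma(K)$. By Lemma \ref{field},
\[
\bar v(x_i)\le\bar v(x^*)+Cs^2-cP_s(x_i),\qquad [v]_{x_i}\le CP_s(x_i)+o(1),\qquad [v]_{x^*}\le Cs^2,
\]
with constants independent of $s_0$. Now move the cell to $x^*$, keeping $(\theta_i,\tilde q_i)$. The weights remain equal to $1$. Since $\delta_1\le Cs_0$ and $\delta$ are small, \eqref{exch} shows that $\Phi$ increases, a contradiction.

Finally, improving a dominated $\theta_i$ would increase $\A$ everywhere, and hence would increase $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix all constants, including $R$. For a word $(Q^1,Q_2,\dots,Q_l)$, take a maximizer of $\Phi$, and glue the cells into $v$ to obtain $u\in H^1_0(\Omega_R)$.

By Lemma \ref{max}, near the maximizer $\Phi$ is, up to a constant, the true energy with the ambient function eliminated. It is stationary in all parameters. Stationarity in $\tilde q_i$ removes the extra term in Proposition \ref{top}, so $u$ solves the equation across each sphere. Stationarity in $x_i$ says that the force on the $i$th cell vanishes. Stationarity in $\theta_i$ and $(C_3)$ then show that $u$ solves the equation in each ball. So $u$ solves \eqref{BN} after scaling back, and it changes sign in every cell.

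The number of towers is at least one, and it is bounded independently of the word. Hence
\[
cl\le E_\lambda(u)=\frac1N\int|u|^{2^*}\le Cl.
\]

It remains to show that, for large $l$, different words of length $l$ give different solutions. In one tower, let $B^1\supset B^2\supset\dots\supset B^l$ be the balls of the successive floors, with lengths $\ell_j$ in their own coordinates. On $B^j\setminus B^{j+1}$, the function $u$ is within $C\ell_j^k$ in $L^{2^*}$ of the two bubbles of floor $j$, and $\ell_{j+1}\le C\ell_j^{1+4/\vartheta}$. The heights of the bubbles increase in the order: dipole of floor $1$, main bubble of floor $1$, dipole of floor $2$, and so on. Consecutive heights at floor $j$ differ by a factor that is at least a positive power of $1/\ell_j$.

Suppose that $u$ also arises from a second word, with balls $\tilde B^j$. For that decomposition, the integral of $|u|^{2^*}$ outside the balls $\tilde B^2$ of all its towers is bounded independently of $l$. So for large $l$ the ball $B^2$ meets one such ball $\tilde B^2$. The radii of $B^1$ and $\tilde B^1$ are comparable, while $B^2$ and $\tilde B^2$ are much smaller and lie near their centers. Hence both lie in $\mathcal O=B^1\cap\tilde B^1$.

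Consider the function
\[
h\mapsto\int_{\mathcal O\cap\{|u|>h\}}|u|^{2^*}
\]
for $h$ above the heights of the first floor. Exclude those $h$ that are within a large fixed factor of the height of some bubble. For all other $h$, this function equals the sum of $\int|V|^{2^*}$ over the taller bubbles $V$, up to a small error. The error is uniform in $l$, because the errors of the floors are summable.

Thus, as a function of $\log h$, it is nearly constant on long intervals. Between these intervals it jumps alternately by $\int U^{2^*}$ and by $\int|Q_j|^{2^*}$. This holds for both words, and $\int|Q^1|^{2^*}\ne\int|Q^2|^{2^*}$. So the two words coincide.

We have found $2^{l-1}$ solutions with energy between $cl$ and $Cl$. Taking $l=\lfloor\Lambda/C\rfloor$ completes the proof.
\end{proof}

\end{document}
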